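# The Artin formalism for unbalanced triple product $p$-adic $L$-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Büyükboduk and Sakamoto conjectured that the $\mathbf g$-dominant $p$-adic $L$-function of $\mathbf f\otimes\mathbf g\otimes\mathbf g^c$ factors on the diagonal, where it has no interpolation property. This was known only when $\mathbf g$ has complex multiplication. We prove the factorisation for all non-CM families, with an exact constant in terms of Heegner points. It follows from a $p$-adic limit formula for triple product central values, valid for arbitrary tame levels and without assuming that $f$ is ordinary. The proof uses a trace formula on the ordinary locus and does not need the Gross–Kudla conjecture.

## 1. Introduction

Fix an odd prime $p$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. All $L$-functions have centre $\frac12$. We write $L$ for the finite part and $\Lambda$ for its product with the gamma factors.

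### 1.1. The problem and previous results

For newforms $f,g$ one has $L(s,f\otimes g\otimes g^c)=L(s,f\otimes\operatorname{ad}g)\,L(s,f)$, where $g^c$ is the conjugate form and $\operatorname{ad}$ has dimension three.

For Hida families $\mathbf f,\mathbf g$, let $\mathcal L^{\mathbf g}(\kappa,\lambda,\mu)$ be Hsieh's $\mathbf g$-dominant $p$-adic $L$-function of $\mathbf f\otimes\mathbf g\otimes\mathbf g^c$ [Hs]. It has no interpolation points with $\lambda=\mu$. Suppose that $\varepsilon(\mathbf f)=-1$ and that the finite local root numbers of the triple product are $+1$. Büyükboduk and Sakamoto [BS, Conjecture 2.1] predict that
$$\mathcal L^{\mathbf g}(\kappa,\lambda,\lambda)^2=\mathscr C(\kappa)\cdot\mathcal L^{\rm ad}(\kappa,\lambda)\cdot{\rm Log}_{\omega_{\mathbf f}}({\rm BK}^\dagger_{\mathbf f}).\tag{1.1}$$
Here $\mathcal L^{\rm ad}$ is a conjectural function interpolating the balanced central values of $f\otimes\operatorname{ad}g$, and ${\rm BK}^\dagger_{\mathbf f}$ is the Beilinson–Kato class. This is the central critical analogue of the factorisations of Gross [Gr] and Dasgupta [Da].

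The best previous results are the following.

* The analogue of (1.1) for Selmer complexes is proved in [BS].
* Büyükboduk and Casazza [BC] prove (1.1), over small discs, when $\mathbf g$ has CM.
* For general $\mathbf g$, [BCPV] reduces (1.1) to the existence of $\mathcal L^{\rm ad}$ and a conjectural extension of the Gross–Kudla formula.

### 1.2. Results

Throughout, $f$ is a newform of weight $k=2r\ge4$, trivial character and level $N_f$ prime to $p$, with $\varepsilon(f)=-1$. It need not be ordinary. Consider the $p$-adic modular function
$$F_f=\sum_{p\nmid m}a_m(f)\,m^{-r}q^m .$$

Call an imaginary quadratic field $K$ *admissible* if all primes dividing $pN_f$ split in it. Let $D$, $\eta_K$, $w_K$ be its discriminant, quadratic character and number of units. Choose $\mathfrak n$ with $\mathcal O_K/\mathfrak n=\mathbb Z/N_f$, and put
$$Y_K=\frac2{w_K}\sum_{\mathfrak a\in{\rm Cl}_K}F_f(\mathbb C/\mathfrak a,\ \mathfrak n^{-1}\mathfrak a/\mathfrak a).$$
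By [BDP], this is a nonzero multiple of the $p$-adic logarithm of the Heegner cycle of $f$.

Call a newform $g$ *admissible* if:

* it is non-CM, ordinary at $p$, of level prime to $p$ and of weight $\ell>r$;
* the local root number of $f\otimes g\otimes g^c$ is $+1$ at every finite prime.

Its level and character are otherwise arbitrary. Let $\alpha,\beta$ be the roots of its Hecke polynomial at $p$, with $\alpha$ a unit, and put
$$\rho=\beta/\alpha,\qquad \mathcal E(f,g)=\frac{1-a_p(f)p^{-r}\rho+p^{-1}\rho^2}{(1-\rho)(1-\rho/p)} .$$
For large $n$, let $g_n$ be the newform of weight $\ell_n=\ell+2(p-1)p^n$ on the branch of the Hida family through $g$.

**Theorem A.** *There is a number $\mathcal H_f\in\overline{\mathbb Q}_p$, depending only on $f$, with the following properties.*

*(i) For every admissible $K$,*
$$\mathcal H_f\cdot|D|^{1/2}\Lambda(\tfrac12,f\otimes\eta_K)=4(-1)^{r-1}\,Y_K^2 .$$

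*(ii) For every admissible $g$, the following $p$-adic limit exists, and*
$$\lim_{n\to\infty}\frac{\Lambda(\frac12,f\otimes g_n\otimes g^c)}{\Lambda(1,\operatorname{ad}g_n)^2}=\mathcal E(f,g)^2\,\frac{\Lambda(\frac12,f\otimes\operatorname{ad}g)}{\Lambda(1,\operatorname{ad}g)^2}\cdot\mathcal H_f .$$

By [W2], $\Lambda(\frac12,f\otimes\eta_K)\ne0$ for some admissible $K$, so (i) determines $\mathcal H_f$.

Now let $\mathbf f,\mathbf g$ be as in (1.1), with coefficient rings $\mathcal R_{\mathbf f},\mathcal R_{\mathbf g}$. Call $(\kappa,\lambda)$ *good* if it corresponds to newforms $f,g$ of level prime to $p$ with $2\le r<\ell$, and $r$ lies in the class modulo $p-1$ prescribed by the self-dual twist of $\mathbf f$. Good points are Zariski dense, and $\epsilon_0=(-1)^{\ell+r-1}$ is constant on them.

The numbers $Y_K$ are interpolated by an element $\mathbf Y_K\in\mathcal R_{\mathbf f}$. Normalise the Mazur–Kitagawa period $\Omega_\kappa$ of sign $(-1)^r$, including its $p$-adic error term, so that some $\mathcal L_K\in\mathcal R_{\mathbf f}$ satisfies
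$$\mathcal L_K(\kappa)=(1-\beta_fp^{-r})^2\,|D|^{1/2}\Lambda(\tfrac12,f\otimes\eta_K)/\Omega_\kappa .$$
Here $\beta_f$ is the non-unit root for $f$. Let
$$\Omega_g=(1-\rho)(1-\rho/p)(-2\sqrt{-1})^{\ell+1}\|g\|^2/\mathfrak c_{\mathbf g}(\lambda)$$
be Hsieh's period, where $\mathfrak c_{\mathbf g}$ generates the congruence ideal. The numbers that $\mathcal L^{\rm ad}$ should interpolate are
$$L^{\rm ad}(\kappa,\lambda)=(1-\beta_fp^{-r})^2\big(1-a_p(f)p^{-r}\rho+p^{-1}\rho^2\big)^2\,\frac{\Lambda(\frac12,f\otimes\operatorname{ad}g)}{\Omega_\kappa\,\Omega_g^2}.$$
This is the formula of [BS, §3.2], with the Euler factor squared as the Coates–Perrin-Riou recipe requires.

**Theorem B.** *Suppose that $\mathbf g$ is non-CM, and let $\mathfrak C_{\rm exc}\in\mathbb Q^\times$ be the constant in Hsieh's interpolation formula. For every admissible $K$ and every good point,*
$$\mathcal L^{\mathbf g}(\kappa,\lambda,\lambda)^2\;\mathcal L_K(\kappa)=4\epsilon_0\,\mathfrak C_{\rm exc}\;L^{\rm ad}(\kappa,\lambda)\;\mathbf Y_K(\kappa)^2.\tag{1.2}$$
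*Choose $K$ with $\mathcal L_K\neq0$. If $\mathbf Y_K=0$, then $\mathcal L^{\mathbf g}$ vanishes on the diagonal. Otherwise there is a unique $\mathcal L^{\rm ad}\in(\mathcal R_{\mathbf f}\widehat\otimes\mathcal R_{\mathbf g})[1/(p\mathbf Y_K)]$ interpolating $L^{\rm ad}$ at the good points with $\mathbf Y_K(\kappa)\ne0$, and*
$$\mathcal L^{\mathbf g}(\kappa,\lambda,\lambda)^2=4\epsilon_0\,\mathfrak C_{\rm exc}\cdot\mathcal L^{\rm ad}(\kappa,\lambda)\cdot\mathbf Y_K^2/\mathcal L_K .$$

To pass to (1.1), use the family version of Perrin-Riou's conjecture, proved in [BC] using [BDV] (see also [BCPV, §2.2.8]). Under the standing hypotheses of those papers, and over a sufficiently small disc, it states that
$$\mathbf Y_K^2=\mathscr A_K\cdot\mathcal L_K\cdot{\rm Log}_{\omega_{\mathbf f}}({\rm BK}^\dagger_{\mathbf f})$$
for an explicit nonzero meromorphic function $\mathscr A_K(\kappa)$, into which we absorb elementary normalising factors. This identity does not involve $\mathbf g$. **Hence (1.1) holds there for every non-CM $\mathbf g$, with $\mathscr C=4\epsilon_0\mathfrak C_{\rm exc}\mathscr A_K$.** If $\mathbf Y_K=0$, both sides of (1.1) vanish.

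We do not prove that $\mathcal L^{\rm ad}$ exists as an *integral* element, which is a separate conjecture in [BS]. Any such element satisfies the factorisation, by (1.2). We also do not compare our constant term by term with the expression for $\mathscr C$ printed in [BS].

### 1.3. Method

The diagonal value of $\mathcal L^{\mathbf g}$ is a diagonal matrix entry of the operator $e_{\rm ord}\circ F_f$ on ordinary forms, so traces detect it. A trace formula expresses these traces through CM values of $F_f$ (§3). The CM values are one fixed $p$-adic number times Fourier coefficients of weight $r+\frac12$ (§4). The trace thereby becomes a Fourier–Jacobi period (§5), whose square is the adjoint $L$-value (§6).

Inserting a function into the Eichler–Selberg formula is an idea of Zagier [Za]. Our proof of the trace formula combines Eichler's residue method with the Dwork–Monsky method [Mo]. The overall structure is a $p$-adic counterpart of Xue's arithmetic seesaw [Xu].

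## 2. Preliminaries

Let $G={\rm GL}_2$, let $\mathbb A^p$ be the finite adeles away from $p$, and let $v$ denote a finite prime. Write $M_2=\mathbb Q\oplus V$ and $x=t+u$, where $V$ is the trace-zero subspace. The quadratic form is $\det x=t^2+\det u$. We write $\omega$ for the Weil representations of these spaces, for the additive character $\psi$ with $\psi_\infty(x)=e^{2\pi ix}$. The group ${\rm PGL}_2$ acts by conjugation.

Give volume $1$ to $\mathbb Z_v$, $M_2(\mathbb Z_v)$, $G(\mathbb Z_v)$, ${\rm SL}_2(\mathbb Z_v)$ and ${\rm PGL}_2(\mathbb Z_v)$. Put $dx=dt\,du$ and $d^\times a=da/|a|$. Petersson products $(\,,)$ use the invariant probability measure. If almost all $c_v$ are the Euler factors of a ratio of $L$-values, then $\prod^*_vc_v$ denotes the product regularised by that ratio. Put $\Gamma^*(w)=\Gamma(w)(4\pi)^{-w}$.

### 2.1. Modular forms

The adelic holomorphic cusp forms of weight $w$ are a direct sum of tempered unitary representations $\tau$ of $G(\mathbb A_f)$. We identify $\xi\in\tau$ with its Kirillov function $W_\xi$ on $\mathbb A_f^\times$. Its restriction to the upper half-plane is
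$$\xi^0=\sum_{n\in\mathbb Q_{>0}}n^{w/2}W_\xi(n)q^n .$$
With the local inner products $\langle W,W\rangle=\int|W|^2d^\times a$, the Rankin–Selberg method gives
$$(\xi,\xi)=\Gamma^*(w)\,{\prod_v}^*\langle\xi_v,\xi_v\rangle,\qquad (g,g)=\Gamma^*(\ell)\,B_g\,\frac{L(1,\operatorname{ad}g)}{\zeta(2)}.\tag{2.1}$$
Here $B_g=\prod_vB_{g,v}$, and $B_{g,v}=\langle W_{g,v},W_{g,v}\rangle\zeta_v(2)/L_v(1,\operatorname{ad}g)$ equals $1$ at good primes.

Let $S_w$ be the space of classical cusp forms of all congruence levels. It is a representation of ${\rm SL}_2(\mathbb A_f)$, or of its double cover if $w$ is half-integral. For integral $w$, Fourier analysis on the determinant shows that $S_w=\bigoplus\tau^0$, an orthogonal sum over classes $[\tau]$ modulo Dirichlet twists. It also shows that $\xi\mapsto\xi^0$ is an isometry if $\tau$ is non-CM.

Let $\tau^p$ denote the component of $\tau$ away from $p$. Tensoring with the Kirillov function $1_{\mathbb Z_p^\times}$ gives the following separation principle.

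**(Sep)** *Let $W_\tau\in\tau^p$ be given for finitely many $\tau$ in distinct twist classes. If $\sum_\tau W_\tau(n_0)=0$ for all positive $n_0\in\mathbb Z_{(p)}^\times$, then $W_\tau=0$ for each non-CM $\tau$.*

Let $\Pi$ be the representation of $f$. Vectors and Schwartz functions given away from $p$ are extended by the standard spherical ones at $p$, unless stated otherwise.

### 2.2. A local identity

In this subsection $\tau$ is a tempered representation of $G(\mathbb Q_v)$. For $\Phi\in\mathcal S(M_2(\mathbb Q_v))$, $B\in{\rm End}(\tau)$ and $0\neq\xi\in\tau$, put
$$\tau(\Phi,a)=\int_{\det x=a}\Phi(x)\tau(x)\,dx,\qquad W_{\Phi,B}(a)=|a|\operatorname{Tr}\big(B\,\tau(\Phi,a)\big),$$
$$A(\Phi,\xi)=\langle\xi,\xi\rangle^{-1}\int|a|\,\tau(\Phi,a)\,\overline{W_\xi(a)}\,d^\times a .$$
The first integral uses the Haar measure of ${\rm SL}_2$. The operators $\tau(\Phi,a)$ and $A(\Phi,\xi)$ have finite rank, and
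$$\langle W_{\Phi,B},\xi\rangle=\langle\xi,\xi\rangle\operatorname{Tr}\big(B\,A(\Phi,\xi)\big).\tag{2.2}$$

By [JL, §13] and [Sh], $W_{\Phi,B}$ lies in the Kirillov model of $\tau$, and $\Phi\mapsto W_{\Phi,B}$ is ${\rm SL}_2$-equivariant. Equivariance for the Weyl element is the Godement–Jacquet functional equation. We use the same notation over $\mathbb A_f$ and $\mathbb A^p$.

For $\breve f\in\Pi_v$ and $A\in\tau\otimes\tau^\vee$, the local trilinear integral is
$$I_v(\breve f,A)=\int_{{\rm PGL}_2(\mathbb Q_v)}\langle h\breve f,\breve f\rangle\,\langle hAh^{-1},A\rangle\,dh ,$$
where operators carry the Hilbert–Schmidt product.

**Lemma 2.1.** *If $\xi$ lies in an irreducible ${\rm SL}_2$-constituent of $\tau$, then*
$$\int_{{\rm SL}_2}\!\int_{{\rm PGL}_2}\langle\omega(\gamma,h)\Phi,\Phi\rangle\langle h\breve f,\breve f\rangle\overline{\langle\gamma\xi,\xi\rangle}\,dh\,d\gamma=\frac{\langle\xi,\xi\rangle^2}{\zeta_v(2)}\,I_v\big(\breve f,A(\Phi,\xi)\big).$$

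*Proof.* Consider the Cartan cell of $({\rm diag}(v^a,v^{-a}),{\rm diag}(v^b,1))$, with $a,b\ge0$. It has volume $O(v^{2a+b})$. On it the first coefficient is $O(v^{-a-\max(a,b)})$, and the product of the other two is $O((1+a)(1+b)v^{-a-b/2})$. So the double integral converges absolutely.

Since $A(h\Phi,\xi)=hA(\Phi,\xi)h^{-1}$, it suffices to prove
$$\int_{{\rm SL}_2}\langle\omega(\gamma)\Phi,\Phi'\rangle\overline{\langle\gamma\xi,\xi\rangle}\,d\gamma=\frac{\langle\xi,\xi\rangle^2}{\zeta_v(2)}\langle A(\Phi,\xi),A(\Phi',\xi)\rangle.\tag{2.3}$$

The restriction of $\tau$ to ${\rm SL}_2$ is the multiplicity-free sum of an $L$-packet, and Plancherel measure is constant on packets. We may therefore regard it as a measure $d\mu$ on twist classes. Along the fibres of $\det$ we have $dx=\zeta_v(2)^{-1}|a|^2\,d^\times a\,d\gamma$. The Plancherel formula on each fibre, together with the equivariance of $W_{\Phi,B}$, gives
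$$\langle\omega(\gamma)\Phi,\Phi'\rangle=\zeta_v(2)^{-1}\int\sum_B\langle\gamma W_{\Phi,B},W_{\Phi',B}\rangle\,d\mu(\tau),$$
where $B$ runs over an orthonormal basis of $\tau\otimes\tau^\vee$.

The left side is a Harish-Chandra Schwartz function of $\gamma$, by the estimate above. Fourier inversion and (2.2) give (2.3) for almost all $\tau$, including all discrete series. Both sides vary continuously in the unitary principal series, so (2.3) always holds. ∎

## 3. A trace formula on the ordinary locus

Let $J\subset G(\widehat{\mathbb Z})$ be a neat open subgroup. The modular curve $Y_J$ classifies pairs $z=(E,\eta J)$ up to isogeny, where $\eta$ trivialises the adelic Tate module. For $x\in{\rm End}(E)\otimes\mathbb Q$ we write $\Phi(x)$ for $\Phi(\eta^{-1}x\eta)$.

Say that $\Phi$ has *level $J$* if $\Phi(h_1xh_2)=\Phi(x)$ whenever $h_1,h_2\in J$ and $\det h_1h_2=1$. The Weil representation preserves this condition. The restriction of $\Phi$ to $\{\det=n\}$ then extends uniquely to a bi-$J$-invariant function supported on $\{\det\in n\det J\}$. Let $T_n(\Phi)$ be the corresponding combination of double coset operators. On $\tau^J$ we have $\tau(\Phi,n)={\rm vol}(J\cap{\rm SL}_2)\,T_n(\Phi)$.

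In this section $J$ is maximal at $p$, $\Phi\in\mathcal S(M_2(\mathbb A^p))$, and $\ell\ge3$. By Hida's classicality theorem [Hi, BP], the ordinary $p$-adic cusp forms of weight $\ell$ and all tame levels form the sum $\bigoplus\tau^p$ over those $\tau$ that are unramified and ordinary at $p$. The identification is by ordinary stabilisation, and $U_p$ acts on $\tau^p$ by the unit root $\alpha_\tau$.

Let $F$ be a $p$-adic modular function of level $J$ vanishing at the cusps. Let
$$\mathcal P_\tau(F)\in{\rm End}(\tau^p)$$
be the diagonal block of the operator $\xi\mapsto e_{\rm ord}(F\xi)$.

Call $z$ *canonical* if $E$ is the canonical lift of an ordinary elliptic curve. For $x\in{\rm End}(E)\otimes\mathbb Z_{(p)}$, let $x_{\rm et}\in\mathbb Z_p$ be its eigenvalue on the étale quotient of $T_pE$.

**Proposition 3.1.** *Let $\Phi$ have level $J$. Fix a positive $n_0\in\mathbb Z_{(p)}^\times$ and put $n=n_0p^i$. As $i\to\infty$,*
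$$\sum_{[\tau]}\frac{n_0^{\ell/2}\alpha_\tau^i}{s(\tau)}\,W_{\Phi,\mathcal P_\tau(F)}(n)+{\rm vol}(J)\sum_{(z,x)}\Phi(x)\,x_{\rm et}^{\ell-2}F(z)\longrightarrow0 .$$
*Here $[\tau]$ runs over the ordinary twist classes and $s(\tau)$ is the number of self-twists. The second sum is over canonical $z$ and $x\in{\rm End}(E)\otimes\mathbb Z_{(p)}$ of degree $n$ with $x_{\rm et}\in\mathbb Z_p^\times$.*

*Proof.* By linearity, assume that $F$ and $\Phi$ are defined over $\mathbb Z_p$. Fix $M\geq1$ and let $R=W(\overline{\mathbb F}_p)/p^M$. Let $X/R$ be the ordinary locus, cusps included, of the compactified modular curve $\overline X$. It is affine. Put $\mathcal M=\Gamma(X,\underline\omega^{\ell-2}\otimes\Omega^1)$, where $\underline\omega$ is the Hodge bundle. On $\mathcal M$, the operator $U_p$ is the trace on differentials along the canonical Frobenius lift ${\rm Fr}$, combined with pullback on $\underline\omega$ by the dual isogeny. We compute in two ways the trace of
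$$T=F\circ U_p^i\circ n_0^{\ell/2-1}T_n(\Phi).$$
Only finitely many operators $T_n(\Phi)$ occur as $i$ varies.

*Step 1: finiteness.* Let $H$ be a level-one lift of a power of the Hasse invariant, of weight $12a$, and put $w=(\Delta^a/H)^{p^M}$. This is a finite flat map $\overline X\to\mathbb P^1$ over $\mathbb Z_p$. Over $R$ we have $X=w^{-1}(\mathbb A^1)$ and ${\rm Fr}^*w=w^p$, and prime-to-$p$ isogenies preserve the polar divisor of $w$.

Over $\mathbb Z_p$, choose a $\mathbb Z_p[w]$-basis $(a_\nu)$ of the sections of $\underline\omega^{\ell-2}\otimes\Omega^1$ on $w^{-1}(\mathbb A^1)$. Let $(b_\nu)$ be the dual basis of sections of $\underline\omega^{2-\ell}$, for the perfect pairing ${\rm Tr}_w(ab)/dw$. Let $\mathcal M_d\subset\mathcal M$ be the $R$-span of the $a_\nu w^m$ with $m<d$.

Since $U_p(w^p\xi)=wU_p\xi$, we have $U_p\mathcal M_d\subset\mathcal M_{d/p+c}$ for some constant $c$. Multiplication by $F$ and the tame Hecke operators increase $d$ by a bounded amount. Hence $T\mathcal M_d\subset\mathcal M_{d/p+c'}$, with $c'$ independent of $i\ge1$. So $\operatorname{Tr}T:=\operatorname{Tr}(T\mid\mathcal M_d)$ is independent of $d\ge d_0$, where $d_0$ does not depend on $i$.

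*Step 2: the spectral side.* Fix $d$ so large that $\mathcal M_d$ also contains $e_{\rm ord}\mathcal M$ and $Fe_{\rm ord}\mathcal M$. For large $i$ we have $T=Te_{\rm ord}$ on $\mathcal M_d$. Thus $\operatorname{Tr}T$ is the reduction of the trace of $e_{\rm ord}T$ on the ordinary forms of level $J$.

As $\chi$ runs over the Dirichlet characters unramified at $p$, the spaces $(\tau^p\otimes\chi)^J$ run over the $J$-eigenspaces in $(\tau^p)^{J\cap{\rm SL}_2}$, each occurring $[\widehat{\mathbb Z}^\times:\det J]$ times. Twisting does not change the diagonal block of $e_{\rm ord}T$, because $\chi$ is trivial on the principal idele $n$. Therefore the trace on ordinary forms is ${\rm vol}(J)^{-1}$ times the first sum in the proposition.

*Step 3: the geometric side.* The operator $T$ is a linear combination of operators $T'\xi=c_{2*}(\mu\,c_1^*\xi)$, one for each double coset. Here $c_1,c_2:C\to X$, where $C$ is the ordinary locus of a modular curve $\overline C$ of level prime to $p$. The map $c_1$ is a degeneracy map, and $c_2$ is the other degeneracy map followed by ${\rm Fr}^i$. The map $\mu:c_1^*\underline\omega^{\ell-2}\to c_2^*\underline\omega^{\ell-2}$ is $c_2^*F$ times pullback by the dual isogeny.

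Put $w_1=c_1^*w$, $w_2=c_2^*w$ and $\varpi=\sum_\nu\mu\,c_1^*a_\nu\,c_2^*b_\nu$. Write ${\rm Res}_X$ and ${\rm Res}_C$ for the sums of residues over these affine curves. The coefficient of $a_\nu w^m$ in $\xi$ is ${\rm Res}_X(\xi b_\nu w^{-m-1})$. Residues commute with traces, so
$$\operatorname{Tr}(T'\mid\mathcal M_d)={\rm Res}_C\Big(\varpi\sum_{m<d}w_1^mw_2^{-m-1}\Big)={\rm Res}_C\Big(\varpi\,\frac{1-(w_1/w_2)^d}{w_2-w_1}\Big).$$
The function $w_1/w_2$ vanishes at the supersingular points. So for large $d$ the differential $\varpi(w_1/w_2)^d/(w_2-w_1)$ is regular there, and the residue theorem on $\overline C$ shows that it contributes zero. Thus
$$\operatorname{Tr}T'={\rm Res}_C\big(\mu\,(c_1,c_2)^*\mathcal K\big),\qquad \mathcal K=\frac{\sum_\nu a_\nu\boxtimes b_\nu}{1\boxtimes w-w\boxtimes1}.$$

Modulo the denominator, the numerator of $\mathcal K$ represents the identity endomorphism, so it is killed by the ideal of the diagonal. Hence $\mathcal K$ is regular except for a simple pole on the diagonal. Over $\mathbb Z_p$ we have $\sum a_\nu b_\nu=dw\ne0$. It follows that the polar part of $\mathcal K$ is $dt_1/(t_2-t_1)$ for any local coordinate $t$.

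So only fixed points contribute. At a cusp, and for large $i$, the pullback of $dt_1/(t_2-t_1)$ has at most a simple pole, while $F$ vanishes. The contribution there is zero.

The other fixed points modulo $p$ are ordinary curves with an endomorphism $x$ in the given double coset, equal to the $p^i$-power Frobenius followed by a prime-to-$p$ quasi-isogeny. By Serre–Tate theory they are the reductions of the pairs $(z,x)$ in the statement. At such a point $c_1$ is étale, $dc_2=0$ over $R$ if $i\ge M$, and $\mu=x_{\rm et}^{\ell-2}F(z)$. The residue is therefore $-x_{\rm et}^{\ell-2}F(z)$.

Comparing Steps 2 and 3 for every $M$ proves the proposition. ∎

## 4. CM values as Fourier coefficients

Put $j=r-1\ge1$. We use the following facts on the Shimura–Waldspurger correspondence ([W2]; see also [GS], and [GI, §16] for the inner product).

* The ${\rm PGL}_2(\mathbb Q_v)$-coinvariants of $\mathcal S(V(\mathbb Q_v))\otimes\Pi_v$ form an irreducible genuine representation $\sigma_v$. The integral $\int\langle h\phi,\phi'\rangle\langle h\breve f,\breve f'\rangle dh$ defines an inner product on it.
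* The involution $\phi(u)\mapsto\phi(-u)$ acts on $\sigma_v$ by $\varepsilon(\Pi_v)$.
* Since $\varepsilon(f)=-1$, the representation $\bigotimes_v\sigma_v$ occurs exactly once in $S_{r+1/2}$.

Thus there is, up to a scalar, a unique nonzero map
$$\vartheta:\mathcal S(V(\mathbb A_f))\otimes\Pi\to S_{r+1/2}$$
that is $G(\mathbb A_f)$-invariant and equivariant for the metaplectic group. Give the newvector of each $\Pi_v$ norm $1$, and scale $\vartheta$ so that
$$\big(\vartheta(\phi,\breve f),\vartheta(\phi,\breve f)\big)=\Gamma^*(r+\tfrac12)\prod_vL_v(\tfrac12,f)^{-1}\int_{{\rm PGL}_2}\langle h\phi_v,\phi_v\rangle\langle h\breve f_v,\breve f_v\rangle\,dh.\tag{4.1}$$
Almost all factors equal $\zeta_v(2)^{-1}$.

Call $\breve f$ *real* if it lies in $\mathbb R[G(\mathbb A_f)]f$. Conjugating $\phi$, $\breve f$ and the Fourier coefficients produces another equivariant map. By uniqueness, we can therefore also arrange that $\vartheta(\phi,\breve f)$ has real coefficients when $\phi$ and $\breve f$ are real.

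### 4.1. Modularity

The next lemma is a higher-weight form of the Gross–Kohnen–Zagier theorem. For the classical Heegner cycles, Du [Du] has recently proved modularity in the Chow group, also using isogeny correspondences. We need an equivariant statement for all test functions, but only in étale cohomology, so we give a proof. Cancelling a theta function is a device from [YZZ].

Let $\mathscr H$ be the rational $p$-adic Tate module on $Y=Y_J/\mathbb Q$, and let $\mathscr V$ be the summand of rank $2j+1$ of ${\rm End}({\rm Sym}^j\mathscr H)$. The projection of ${\rm Sym}^j(t+u)$ to $\mathscr V$ is independent of $t$, because this representation does not occur in ${\rm Sym}^iV$ for $i<j$. Call it $u^{[j]}$. For $m>0$ put
$$Z(m,\phi)=\sum_{(z,u):\ u^2=-m}\phi(u)\,[z,u^{[j]}]\ \in H^2(Y,\mathscr V(1)).$$
Here $u\in{\rm End}(E)\otimes\mathbb Q$, brackets denote Gysin classes, and cohomology is continuous étale cohomology with scalars extended to $\overline{\mathbb Q}_p$. These classes are compatible with shrinking $J$, and are $G(\mathbb A_f)$-equivariant in $\phi$.

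**Lemma 4.1.** *For every linear form $\mathsf l$ on $\varinjlim_JH^2(Y_J,\mathscr V(1))$, the series $\mathsf h(\phi)=\sum_{m>0}\mathsf l(Z(m,\phi))q^m$ lies in $S_{r+1/2}$. The map $\phi\mapsto\mathsf h(\phi)$ is equivariant for the metaplectic group.*

*Proof.* Let $\Phi$ have level $J$. Each Hecke correspondence in $T_n(\Phi)$ carries the section ${\rm Sym}^j$ of its universal quasi-isogeny. Together they give a class $C_n(\Phi)$ in $H^2(Y^2,\mathscr W(1))$, where $\mathscr W={\rm Sym}^j\mathscr H\boxtimes{\rm Sym}^j\mathscr H^\vee$.

Since $j>0$, the geometric cohomology of $\mathscr W$ vanishes in degrees $0$ and $1$. So this group injects into its geometric counterpart, which is ${\rm Hom}(H^1_c,H^1)$ for the coefficient system ${\rm Sym}^j\mathscr H$. The image of $C_n(\Phi)$ is the Hecke operator. It factors through interior cohomology, where by Eichler–Shimura it acts as $n^{j/2}T_n(\Phi)$ on representations of weight $j+2$.

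Let $\Delta_Y$ be the diagonal. It follows that there are $B_\tau\in{\rm End}(\tau^J)$, independent of $n$ and $\Phi$, such that
$$\mathsf l(\Delta_Y^*C_n(\Phi))=\sum_\tau n^{(j+2)/2}\,W_{\Phi,B_\tau}(n).$$
Hence $\Theta(\Phi)=\sum_n\mathsf l(\Delta_Y^*C_n(\Phi))q^n$ lies in $S_{j+2}$ and is ${\rm SL}_2(\mathbb A_f)$-equivariant in $\Phi$.

The double coset of a rational scalar gives the diagonal with a scalar section, which projects to zero in $\mathscr V$. Every other correspondence meets the diagonal transversally, at the pairs $(z,t+u)$ with $u\ne0$. Therefore
$$\Theta(\phi_0\otimes\phi)=\theta(\phi_0)\,\mathsf h(\phi),\qquad\theta(\phi_0)=\sum_{t\in\mathbb Q}\phi_0(t)q^{t^2}.$$
Jacobi's function $\theta(1_{\widehat{\mathbb Z}})$ has no zero in the upper half-plane, so $\mathsf h(\phi)$ is holomorphic. Equivariance of $\Theta$ and $\theta$ gives that of $\mathsf h$. All translates of $\mathsf h(\phi)$ then have only positive exponents, so it is a cusp form. ∎

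### 4.2. Logarithms

Let $d=q\,d/dq$, and let $\breve f^{[p]}$ denote the $p$-depletion of $\breve f\in\Pi^p$. Put $F_{\breve f}=d^{-r}\breve f^{[p]}$. This is a $p$-adic modular function vanishing at the cusps, and it depends $G(\mathbb A^p)$-equivariantly on $\breve f$.

**Proposition 4.2.** *There is $y_f\in\overline{\mathbb Q}_p$ with the following properties. For $\phi\in\mathcal S(V(\mathbb A^p))$ and $\breve f\in\Pi^p$, write $y_f\,\vartheta(\phi,\breve f)=\sum c(m,\phi)q^m$.*

*(a) If $m>0$ and $m=-e^2$ with $e\in\mathbb Z_p^\times$, then*
$$c(m,\phi)=2e^j\,{\rm vol}(J)\sum_{(z,u):\ u_{\rm et}=e}\phi(u)F_{\breve f}(z).$$
*The sum is over canonical $z$ and $u\in{\rm End}(E)\otimes\mathbb Z_{(p)}$ with $u^2=-m$.*

*(b) Put $\phi'(u)=\phi(pu)$. For $m\in\mathbb Z_{(p)}$,*
$$c(p^2m,\phi)-a_p(f)\,c(m,\phi')+p^{2r-1}c(m/p^2,\phi'')=-p^{r-1}\Big(\frac{-m}p\Big)c(m,\phi').$$

*Proof.* By Hochschild–Serre, the $\Pi$-isotypic part of $\varinjlim H^2(Y_J,\mathscr V(1))$ is $H^1(\mathbb Q,V_f)\otimes\Pi$, where $V_f$ is the self-dual Galois representation of $f$. Pairing with $\breve f$ gives classes $Z(m,\phi,\breve f)\in H^1(\mathbb Q,V_f)$. For $m$ as in (a), every point that occurs has $\mathbb Z_p[u]\simeq\mathbb Z_p^2$ acting on $E[p^\infty]$, and so is canonical.

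We use two results of [BDP, §3]. They apply to any level prime to $p$, after passing to a cover by some $X_1(N)$. Let $\mathcal F$ be the Coleman primitive of the $\mathscr V$-valued differential $\omega_{\breve f}$.

1. For canonical $z$, the class $[z,u^{[j]}]$ is crystalline. Its Bloch–Kato logarithm, evaluated at $\omega_{\breve f}$, is $\langle\mathcal F(z),u^{[j]}\rangle$, up to a universal sign.
2. The primitive $\mathcal F^{[p]}=(1-a_p(f)p^{-r}{\rm Fr}^*+p^{-1}{\rm Fr}^{*2})\mathcal F$ of the depleted form satisfies $\langle\mathcal F^{[p]}(z),u^{[j]}\rangle=c_j\,u_{\rm et}^jF_{\breve f}(z)$, where $c_j\neq0$ depends only on $j$.

The second is [BDP, Proposition 3.24]. Indeed, $u$ acts on the Hodge and unit-root lines by opposite scalars $\pm u_{\rm et}$, so $u^{[j]}$ is a fixed multiple of $u_{\rm et}^j$ times the middle basis vector.

The map ${\rm Fr}$ permutes the pairs $(z,u)$ and preserves $\phi(u)$. After summation, the operator in (2) therefore becomes the scalar $1-a_p(f)p^{-r}+p^{-1}$, which is nonzero by Deligne's bound. So a constant multiple $\mathsf l$ of the logarithm, extended linearly in any way to $H^1(\mathbb Q,V_f)$, satisfies
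$$\mathsf l(Z(m,\phi,\breve f))=e^j\,\Sigma_e(\phi)+(-e)^j\,\Sigma_{-e}(\phi),\qquad\Sigma_e(\phi)={\rm vol}(J)\sum_{u_{\rm et}=e}\phi(u)F_{\breve f}(z).$$
By Lemma 4.1 and the uniqueness of $\vartheta$, there is a single scalar $y_f$ such that $\sum_m\mathsf l(Z(m,\phi,\breve f))q^m=y_f\vartheta(\phi,\breve f)$ for all $\phi$ and $\breve f$.

Now $\Sigma_e$ is a $G(\mathbb A^p)$-invariant form on $\mathcal S(V(\mathbb A^p))\otimes\Pi^p$, and $\Sigma_{-e}(\phi)=\Sigma_e(\phi(-\,\cdot))$. Hence
$$\Sigma_{-e}=\prod_v\varepsilon(\Pi_v)\cdot\Sigma_e=(-1)^r\varepsilon(f)\,\Sigma_e=(-1)^j\,\Sigma_e .$$
This proves (a).

For (b), let $L=V(\mathbb Z_p)$. Counting the neighbours of a vertex of the Bruhat–Tits tree that are stable under $u$ gives
$$T_p1_L=1_{p^{-1}L}+\Big(\frac{-m}p\Big)1_L+p\,1_{pL}\qquad\text{on }\{\det u=m\}.$$
Here $T_p$ is the sum over the $p+1$ neighbours, and it acts on the spherical vector of $\Pi_p$ by $p^{1-r}a_p(f)$. Also $Z(m,\phi(t\,\cdot))=t^{-j}Z(t^2m,\phi)$ for $t\in\mathbb Q^\times$ and $\phi\in\mathcal S(V(\mathbb A_f))$. Applying these two identities to $\phi'\otimes1_L$ gives (b). ∎

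## 5. Comparison with a Rankin–Cohen bracket

Let $g$ be admissible, and from now on let $\tau$ be its representation. Put $\mathcal P(\breve f)=\mathcal P_\tau(F_{\breve f})$. The map $\mathcal P:\Pi^p\to{\rm End}(\tau^p)$ is $G(\mathbb A^p)$-equivariant.

Write $\nu=\ell-r-1=2s+\epsilon$ with $\epsilon\in\{0,1\}$, and put $\theta_\epsilon(\phi_0)=\sum\phi_0(t)t^\epsilon q^{t^2}$. Let $\delta$ be the Maass–Shimura operator, equal to $d-w/(4\pi y)$ in weight $w$, and let ${\rm Hol}$ be holomorphic projection. For $\Phi=\phi_0\otimes\phi\in\mathcal S(M_2(\mathbb A^p))$ define
$$R(\Phi,\breve f)={\rm Hol}\big(\vartheta(\phi,\breve f)\cdot\delta^s\theta_\epsilon(\phi_0)\big)\in S_\ell .$$
This form is ${\rm SL}_2(\mathbb A^p)$-equivariant in $\Phi$ and fixed by ${\rm SL}_2(\mathbb Z_p)$. Its $\tau^0$-component is therefore given by a vector $R_\tau(\Phi,\breve f)\in\tau^p$.

**Proposition 5.1.** $\quad W_{\Phi,\mathcal P(\breve f)}=-2^{\ell-3}\,y_f\,\mathcal E(f,g)\,R_\tau(\Phi,\breve f)$.

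*Proof.* The form $R$ is a Rankin–Cohen bracket, congruent to $\vartheta\cdot d^s\theta_\epsilon$ modulo the image of $d$. So the $n$-th coefficient of $y_fR$ is
$$a(n,\Phi)=\sum_{t\in\mathbb Z_{(p)}}\phi_0(t)\,P(t,n)\,c(n-t^2,\phi),$$
where $P\in\mathbb Q[t,n]$ satisfies $P(pt,p^2n)=p^\nu P(t,n)$ and $P(t,0)=t^\nu$. Let $b(n,\Phi)$ be the subsum over $p\nmid t$. Put $\Phi'(x)=\Phi(px)$ and $n=n_0p^i$.

For $i\ge4$ we claim that
$$a(n,\Phi)-a_p(f)p^\nu a\big(\tfrac n{p^2},\Phi'\big)+p^{2r-1+2\nu}a\big(\tfrac n{p^4},\Phi''\big)=b(n,\Phi)-p^{r-1+\nu}\,b\big(\tfrac n{p^2},\Phi'\big).\tag{5.1}$$
Rescale the summation variables on the left so that all three sums involve $\phi_0(t)P(t,n)$. The terms with $p\nmid t$ give $b(n,\Phi)$. For $t=pt'$ put $m=n/p^2-t'^2$. By Proposition 4.2(b), the coefficient of $\phi_0(t)P(t,n)$ is $-p^{r-1}(\frac{-m}p)c(m,\phi')$. The symbol is $1$ if $p\nmid t'$ and $0$ otherwise. This proves (5.1).

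We now evaluate $b$ and $a$ up to terms $o(1)$ that tend $p$-adically to $0$ as $i\to\infty$.

Write the endomorphisms in Proposition 3.1 as $x=t+u$. The condition on $x_{\rm et}$ says that $t$ is a unit and that $u_{\rm et}$ is the square root of $t^2-n$ congruent to $t$ modulo $p^i$. In particular $x_{\rm et}\equiv2t\pmod{p^i}$. The sums $\Sigma_e(\phi)$ are uniformly bounded, and $\ell-2-j=\nu$. So Propositions 3.1 and 4.2(a) give
$$2^{\ell-3}\,b(n,\Phi)=-\sum_{[\tau']}\frac{n_0^{\ell/2}\alpha_{\tau'}^i}{s(\tau')}\,W_{\Phi,\mathcal P_{\tau'}(F_{\breve f})}(n)+o(1).\tag{5.2}$$

Next decompose $R$ into twist classes. For a CM class $[\tau']$, define $R_{\tau'}$ to be the lift orthogonal to the kernel of restriction. The spherical vector at $p$ contributes $(\alpha_{\tau'}^{i+1}-\beta_{\tau'}^{i+1})/(\alpha_{\tau'}-\beta_{\tau'})$ to the $n$-th coefficient. This tends to $0$ unless $\tau'$ is ordinary. Summing over the ordinary classes, we get
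$$a(n,\Phi)=y_f\sum_{[\tau']}\frac{n_0^{\ell/2}\alpha_{\tau'}^i}{1-\rho_{\tau'}}\,R_{\tau'}(\Phi,\breve f)(n)+o(1).\tag{5.3}$$

On $\mathbb A^p$ we have $\Phi'=\omega({\rm diag}(p,p^{-1}))\Phi$. The central element $p^{-1}$ acts on $\tau'^p$ by $\alpha_{\tau'}\beta_{\tau'}p^{1-\ell}$. By equivariance, replacing $(n,\Phi)$ by $(n/p^2,\Phi')$ therefore multiplies the $\tau'$-terms of (5.2) and (5.3) by $\rho_{\tau'}p^{1-\ell}$.

Substitute (5.2) and (5.3) in (5.1), and let $i$ run through the factorials. Then $\alpha_{\tau'}^i\to1$ in $\overline{\mathbb Q}_p$ and $p^i\to1$ in $(\mathbb A^p)^\times$. In the limit we obtain a relation for every $n_0$, and (Sep) isolates its $\tau$-term. Since $\nu+1-\ell=-r$, that term reads
$$2^{\ell-3}y_f\,\frac{1-a_p(f)p^{-r}\rho+p^{-1}\rho^2}{1-\rho}\,R_\tau(\Phi,\breve f)=-(1-\rho/p)\,W_{\Phi,\mathcal P(\breve f)}.\qquad∎$$

## 6. Squares of periods

### 6.1. Three period formulas

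We first compute the archimedean integrals. With our finite measures, Tamagawa measure on ${\rm SL}_2$ and on ${\rm PGL}_2$ induces $\frac6\pi y^{-2}dx\,dy$ on the upper half-plane. The squared absolute value of the normalised lowest-weight matrix coefficient of weight $w$ then has integral $24/(w-1)$.

Let $e_a,e_b$ be unit lowest-weight vectors of weights $a,b$, and put $w=a+b+2s$. The raising operator $X=-4\pi\delta$ satisfies $\|X^ie_a\|^2=i!\,(a)_i$. The vector
$$\sum_{i=0}^s(-1)^i\frac{X^ie_a\otimes X^{s-i}e_b}{i!\,(a)_i\,(s-i)!\,(b)_{s-i}}$$
is a lowest-weight vector of weight $w$. It has inner product $1$ with $e_a\otimes X^se_b$. By Vandermonde's identity its squared norm is $(w-s-1)_s/(s!\,(a)_s(b)_s)$.

Let $C(a,b,s)$ be the integral of the matrix coefficient of $e_a\otimes\delta^se_b$ against the conjugate of that of $e_w$. Schur orthogonality now gives
$$C(a,b,s)\,\frac{\Gamma^*(a)\Gamma^*(b)}{\Gamma^*(w)}=24\,\frac{s!\;\Gamma(a+s)\,\Gamma(b+s)\,\Gamma(w-s-1)}{\Gamma(w)^2}.\tag{6.1}$$

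For a pure tensor $\xi$, write $m_\xi(\gamma)=\langle\gamma\xi_v,\xi_v\rangle/\langle\xi_v,\xi_v\rangle$. Let $\mathsf h$ be a pure tensor in the image of $\vartheta$, and let $\xi\in\tau$. In our normalisations, the formulas we use read as follows.

*Ichino's formula* [I2]. Let $\xi'$ be a pure tensor of weight $\ell+k+2t$ with the same central character as $\xi$. Then
$$\frac{|(\xi\,\delta^t\breve f,\xi')|^2}{(\breve f,\breve f)(\xi,\xi)(\xi',\xi')}=\frac14\,C(\ell,k,t)\,{\prod_v}^*\int_{{\rm PGL}_2}m_{\breve f}\,m_\xi\,\overline{m_{\xi'}}\,dh.\tag{6.2}$$
The unramified factor is $\zeta_v(2)^2$ times the central triple product factor, divided by the three adjoint factors at $1$.

*Qiu's Fourier–Jacobi formula* [Q1, Theorem 4.5].
$$\frac{|(\mathsf h\,\delta^s\theta_\epsilon(\phi_0),\xi^0)|^2}{(\mathsf h,\mathsf h)(\xi,\xi)}=\frac12\,C(r+\tfrac12,\epsilon+\tfrac12,s)\,\Gamma^*(\epsilon+\tfrac12)\,{\prod_v}^*\int_{{\rm SL}_2}m_{\mathsf h}\,\langle\omega(\gamma)\phi_{0,v},\phi_{0,v}\rangle\,\overline{m_\xi}\,d\gamma.\tag{6.3}$$

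*The Whittaker period formula* of Waldspurger, Baruch–Mao and Qiu [Q2].
$$\frac{|a_m(\mathsf h)|^2}{(\mathsf h,\mathsf h)}=\frac12\,\frac{m^{r-1/2}}{\Gamma^*(r+\frac12)}\,{\prod_v}^*\int_{\mathbb Q_v}m_{\mathsf h}\!\begin{pmatrix}1&b\\0&1\end{pmatrix}\psi_v(-mb)\,db.\tag{6.4}$$
These are stable integrals. If the $m$-th coefficient vanishes on the whole representation, then the right side vanishes by Waldspurger's criterion.

As a check on normalisations, at level one (6.3) with $\ell=r+1$ gives Ichino's formula [I1], and (6.4) gives the Kohnen–Zagier formula.

Define
$$\mathcal H_f=\frac{y_f^2}{2\,B_f\,\Gamma_{\mathbb C}(r)\,L(1,\operatorname{ad}f)},\qquad\Gamma_{\mathbb C}(r)=2(2\pi)^{-r}\Gamma(r).\tag{6.5}$$

### 6.2. Proof of Theorem A(i)

Let $J_0=\prod J_{0,v}$ be the level $\Gamma_0(N_f)$. Embed $\mathcal O_K$ in the Eichler order according to $\mathfrak n$, and put $u_0=\sqrt D/2$ and $m=|D|/4$. Choose real functions $\phi_v$ whose restriction to $\{\det u=m\}$ is the indicator function of the $J_{0,v}$-orbit $O_v$ of $u_0$. For $v\nmid2N_f$ we can and do take $\phi_v=1_{V(\mathbb Z_v)}$.

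For one choice of $e=\pm\sqrt{-m}$, the pairs in Proposition 4.2(a) are those lying over the Heegner points that define $Y_K$. Each Heegner point has $[J_0:J]/w_K$ preimages. Hence
$$y_f\,a_m(\vartheta(\phi,f))=e^j\,{\rm vol}(J_0)\,Y_K.\tag{6.6}$$

Now insert (4.1) in (6.4). The integral over $b$ restricts the integral over $V$ to $\{\det u=m\}$, with the measure $du/d(\det u)$. This quadric is a single orbit, with stabiliser $K_v^\times/\mathbb Q_v^\times$. The local factor thus becomes
$$L_v(\tfrac12,f)^{-1}\,{\rm vol}(O_v)\,{\rm vol}(J_{0,v})\sum_{t\in K_v^\times/\mathbb Q_v^\times\mathcal O_{K,v}^\times}\langle tf_v,f_v\rangle .$$

The matrices in $M_2(\mathbb Z_v)$ with the characteristic polynomial of a generator of $\mathcal O_{K,v}$ form one $G(\mathbb Z_v)$-orbit, and they are the points of a smooth scheme. Counting points modulo $v$ gives
$${\rm vol}(O_v)=|2|_v\,{\rm vol}(J_{0,v})\,L_v(1,\eta_K)/\zeta_v(2).$$
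The factor $|2|_v$ comes from ${\rm tr}\,x=2t$.

The toric sum equals
$$\frac{\zeta_v(2)\,L_v(\frac12,f)\,L_v(\frac12,f\otimes\eta_K)}{B_{f,v}\,L_v(1,\operatorname{ad}f)\,L_v(1,\eta_K)}$$
(compare [W1]). Indeed, for split $v$ the Kirillov model gives $L_v(\frac12,f)^2/(\zeta_v(1)\langle W_{f,v},W_{f,v}\rangle)$. For inert $v$ the sum is $1$, and for ramified $v$ it is $1+v^{1-r}a_v(f)/(v+1)$.

Multiplying over $v$, and using that $a_m$ is real, we obtain
$$a_m(\vartheta(\phi,f))^2=\frac{m^{r-1/2}\,{\rm vol}(J_0)^2\,L(\frac12,f\otimes\eta_K)}{4\,B_f\,L(1,\operatorname{ad}f)}.$$
Square (6.6), and use $e^{2j}=(-m)^{r-1}$, $\sqrt m=|D|^{1/2}/2$ and (6.5). This gives Theorem A(i). ∎

### 6.3. The square of the $p$-adic period

Let $\chi$ be the central character of $\tau$. The conjugation $\xi\mapsto\xi^c$ given by $W_{\xi^c}(a)=\overline{W_\xi(-a)}$ commutes with $G(\mathbb A_f)$, with products, with $\delta$ and with ${\rm Hol}$. It fixes the real vectors of $\Pi$.

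Put $\dagger\xi=\xi^c\cdot(\chi\circ\det)$. This is an antiunitary operator on $\tau$ with
$$\dagger^2=\pm1,\qquad\dagger\,\tau(x)\,\dagger^{-1}=\chi(\det x)^{-1}\tau(x).$$
Call an operator *real* if it commutes with $\dagger$. A real operator of finite rank has real trace.

Let $I^\natural(\breve f,A)$ be the product of the local forms $I_v$, each divided by the ratio of local $L$-factors described after (6.2). It is a Hermitian form on $\Pi^p\otimes\tau^p\otimes\tau^{p\vee}$. By Prasad's theorem [Pr] and the assumption on local root numbers, the invariant linear forms on this space form a line. The form $I^\natural$ is a positive multiple of the squared absolute value of a generator [SV, §§6.2, 6.4].

**Proposition 6.1.** *For real $\breve f\in\Pi^p$ and real $A\in\tau^p\otimes\tau^{p\vee}$,*
$$\operatorname{Tr}\big(\mathcal P(\breve f)A\big)^2=\frac{B_f}4\,\mathcal H_f\,\mathcal E(f,g)^2\,\frac{\Lambda(\frac12,f\otimes\operatorname{ad}g)}{\Lambda(1,\operatorname{ad}g)^2}\,I^\natural(\breve f,A).$$

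*Proof.* An operator $B$ with $W_{\Phi,B}=0$ for all $\Phi$ is zero. So if $y_f=0$, both sides vanish by Proposition 5.1.

Assume $y_f\ne0$. Deligne's bound gives $\mathcal E(f,g)\ne0$, so we can put $\mathcal P^\circ=\mathcal P/(y_f\mathcal E(f,g))$. Then
$$W_{\Phi,\mathcal P^\circ(\breve f)}=-2^{\ell-3}R_\tau(\Phi,\breve f).\tag{6.7}$$

*Reality.* Let $\Phi$ and $\breve f$ be real. Then $R(\Phi,\breve f)$ has real coefficients. So does its $\tau^0$-component, since $\tau^c$ is a twist of $\tau$. Thus (6.7) takes real values at all positive $n_0\in\mathbb Z_{(p)}^\times$.

The operators $\tau(\Phi,n_0)$ are real. Hence $B=\mathcal P^\circ(\breve f)-\dagger\,\mathcal P^\circ(\breve f)\,\dagger^{-1}$ satisfies $W_{\Phi,B}(n_0)=0$ for all $\Phi$ and $n_0$, and (Sep) gives $B=0$. Therefore $\operatorname{Tr}(\mathcal P^\circ(\breve f)A)$ is real for real data, and it remains to compute its absolute value.

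*Absolute value.* By multiplicity one, it suffices to do this on a spanning set. Take pure tensors $\breve f$ and $A=A(\phi_0\otimes\phi,\xi)$, with each $\xi_v$ in an irreducible ${\rm SL}_2$-constituent. These span, as one sees by taking $\Phi_v\in C_c^\infty(G(\mathbb Q_v))$ at any given finite set of primes. By (2.2) and (6.7),
$$\operatorname{Tr}(\mathcal P^\circ(\breve f)A)=-2^{\ell-3}\,\big(\vartheta(\phi,\breve f)\,\delta^s\theta_\epsilon(\phi_0),\ \xi^0\big)\big/(\xi,\xi).$$

Apply (6.3). By (4.1), its local integrals are the double integrals of Lemma 2.1. With (2.1) we obtain
$$|\operatorname{Tr}(\mathcal P^\circ(\breve f)A)|^2=\frac{2^{2\ell-7}}{\zeta(2)}\;C(r+\tfrac12,\epsilon+\tfrac12,s)\,\frac{\Gamma^*(r+\frac12)\Gamma^*(\epsilon+\frac12)}{\Gamma^*(\ell)}\;{\prod_v}^*\frac{I_v(\breve f,A)}{L_v(\frac12,f)}.$$
By (6.1) and the duplication formula, this equals
$$\frac9\pi\cdot\frac{\Gamma(\ell-r)\,\Gamma(\ell+r-1)}{\Gamma(\ell)^2}\cdot\frac{\zeta(2)^2\,L(\frac12,f\otimes\operatorname{ad}g)}{L(1,\operatorname{ad}f)\,L(1,\operatorname{ad}g)^2}\;I^\natural(\breve f,A).$$

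The gamma factor of $\Lambda(\frac12,f\otimes\operatorname{ad}g)$ is $\Gamma_{\mathbb C}(\ell-r)\Gamma_{\mathbb C}(r)\Gamma_{\mathbb C}(\ell+r-1)$, and that of $\Lambda(1,\operatorname{ad}g)$ is $\pi^{-1}\Gamma_{\mathbb C}(\ell)$. So the last expression is
$$\frac1{8\,\Gamma_{\mathbb C}(r)\,L(1,\operatorname{ad}f)}\cdot\frac{\Lambda(\frac12,f\otimes\operatorname{ad}g)}{\Lambda(1,\operatorname{ad}g)^2}\;I^\natural(\breve f,A).$$
Multiply by $y_f^2\mathcal E(f,g)^2$ and use (6.5). ∎

## 7. Proof of Theorem A(ii)

Choose real $\breve f$ and $A$ with $I^\natural(\breve f,A)\ne0$. They are spherical outside a finite set $S$ of primes different from $p$, which we take to contain all bad primes.

Let $\tau_n$ be the representation of $g_n$. It has central character $\chi$, so $\dagger$ acts on it. Normalise the inner products on $\tau$ and $\tau_n$ so that $g$ and $g_n$ have norm $1$. All limits below are $p$-adic.

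**Step 1: the bad primes.** We use the rigidity of local types in Hida families [Hs, §3]. For $v\in S$ and large $n$, one of the following holds.

* The representation $\tau_{n,v}\simeq\tau_v$ is a fixed discrete series.
* We have $\tau_v=\chi_1\boxplus\chi_2$ and $\tau_{n,v}=\chi_1\mu_n\boxplus\chi_2\mu_n^{-1}$, where $\mu_n$ is unitary and unramified, and $X_n=\mu_n(v)\to1$.

In the second case, the local $L$-factors and root numbers that we use, and $B_{g_n,v}$, are rational functions of $X_n$. By temperedness they are regular and nonzero at $1$. So they converge to their values for $g$.

Let $E$ be the orthogonal projection onto $g$, and define $E_n:\tau_n\to\tau$ by $\xi\mapsto\langle\xi,g_n\rangle g$. Write $A=\sum c_i\,x_iEx_i'$ with $x_i,x_i'\in G(\mathbb Q_S)$. Put
$$A_n'=\sum c_i\,x_iE_nx_i',\qquad A_n=\tfrac12\big(A_n'+\dagger A_n'\dagger^{-1}\big).$$
Then $A_n$ is real. The vector $\dagger g_n$ is a fixed Atkin–Lehner translate of $g_n$, multiplied by a product of local root numbers. So $A_n$ is a combination of a fixed finite list of operators $xE_nx'$. Its coefficients and their complex conjugates converge, and the limiting combination of the $xEx'$ is $A$.

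We claim that
$$I^\natural(\breve f,A_n)\to I^\natural(\breve f,A),\tag{7.1}$$
where the left side is formed with the local factors of $\Pi\otimes\tau\otimes\tau_n^\vee$. Only the principal series case needs an argument. There the matrix coefficients of translates of the newvector are Laurent polynomials in $X_n$. Far enough along the diagonal torus they satisfy a linear recurrence whose two roots are constant multiples of $X_n^{\pm1}$. The coefficients of $\Pi_v$ and $\tau_v$ satisfy fixed recurrences.

By the Cartan decomposition, each local integral is then a finite sum of recurrent series, hence a rational function of $X_n$. On the unit circle the characteristic roots of these series have absolute value at most $v^{-1/2}$, by temperedness. So the rational function is regular at $1$, which proves (7.1).

**Step 2: the periods converge.** Put $t_n=(p-1)p^n-r$, so that $\ell_n=\ell+k+2t_n$. Let $\mathcal T_n(\breve f):\tau\to\tau_n$ send $\xi$ to the $\tau_n$-component of ${\rm Hol}(\xi\,\delta^{t_n}\breve f)$. This operator is real, so
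$$P_n=\operatorname{Tr}\big(\mathcal T_n(\breve f)A_n\big)$$
is a real number. We claim that
$$P_n\to\operatorname{Tr}\big(\mathcal P(\breve f)A\big).\tag{7.2}$$

By Step 1 and equivariance, it suffices to show that $\langle\mathcal T_n(f')\xi,g_n\rangle\to\langle\mathcal P(f')\xi,g\rangle$ for fixed $f'\in\Pi^p$ and $\xi\in\tau^p$. The left side is the coefficient of $g_n$ in the average of ${\rm Hol}(\xi\,\delta^{t_n}f')$ over the level group of the newform.

By Hida's identity [Hi, Chapter 10], and because $d^{t_n}f'\to F_{f'}$,
$$e_{\rm ord}{\rm Hol}(\xi\,\delta^{t_n}f')=e_{\rm ord}(\xi\,d^{t_n}f')\longrightarrow e_{\rm ord}(\xi F_{f'}).$$
Since $U_pF_{f'}=0$, we may replace $\xi$ on the right by its ordinary stabilisation. Moreover $e_{\rm ord}g_n$ is $(1-\rho_{g_n})^{-1}$ times the ordinary stabilisation of $g_n$, and $\rho_{g_n}\to0$. Finally, Hida's Hecke algebra is étale over weight space at $g$, so the projectors onto the stabilisations of the $g_n$ converge to the projector onto that of $g$. This proves (7.2).

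**Step 3: Ichino's formula.** By (6.2), read as an identity of Hermitian forms,
$$P_n^2=\frac{C(\ell,k,t_n)}4\,\frac{(f,f)(g,g)}{(g_n,g_n)}\,\frac{\zeta(2)^2\,L(\frac12,f\otimes g_n\otimes g^c)}{L(1,\operatorname{ad}f)\,L(1,\operatorname{ad}g)\,L(1,\operatorname{ad}g_n)}\,I^\natural(\breve f,A_n).$$
The gamma factor of the triple product is $\Gamma_{\mathbb C}(t_n+1)\Gamma_{\mathbb C}(t_n+k)\Gamma_{\mathbb C}(t_n+\ell)\Gamma_{\mathbb C}(\ell_n-t_n-1)$. Using (2.1) and (6.1), we obtain
$$P_n^2=\frac{B_f}4\cdot\frac{B_g}{B_{g_n}}\cdot\frac{\Lambda(\frac12,f\otimes g_n\otimes g^c)}{\Lambda(1,\operatorname{ad}g_n)^2}\;I^\natural(\breve f,A_n).$$

Let $n\to\infty$, use (7.1) and (7.2), and compare with Proposition 6.1. Cancelling the nonzero number $\frac14B_fI^\natural(\breve f,A)$ gives Theorem A(ii). ∎

## 8. Proof of Theorem B

Let $(\kappa,\lambda)$ be good. Specialisations of weight at least $2$ of a non-CM family are non-CM, so $g$ is admissible. Let $\lambda_n\to\lambda$ be the points corresponding to the $g_n$.

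The points $(\kappa,\lambda_n,\lambda)$ are $\mathbf g$-dominant. Hsieh's interpolation formula ([Hs, Theorem A], recalled in [BS, §3.1]) reads
$$\mathcal L^{\mathbf g}(\kappa,\lambda_n,\lambda)^2=(-1)^\ell\,\mathfrak C_{\rm exc}\;\mathcal E_n\;\Lambda(\tfrac12,f\otimes g_n\otimes g^c)\big/\Omega_{g_n}^2 .$$
The modified Euler factor $\mathcal E_n$ is a product of a fixed number of terms $1-c$ with ${\rm ord}_p(c)\ge t_n$. Hence $\mathcal E_n\to1$.

By (2.1), the classical Petersson norm satisfies $2^\ell\|g\|^2=[{\rm SL}_2(\mathbb Z):\Gamma_0(N_g)]\,B_g\,\Lambda(1,\operatorname{ad}g)$, and likewise for $g_n$. We also have $B_{g_n}\to B_g$, $\rho_{g_n}\to0$ and $\mathfrak c_{\mathbf g}(\lambda_n)\to\mathfrak c_{\mathbf g}(\lambda)\neq0$. Therefore
$$\frac{\Lambda(1,\operatorname{ad}g_n)^2}{\Omega_{g_n}^2}\longrightarrow(1-\rho)^2(1-\rho/p)^2\,\frac{\Lambda(1,\operatorname{ad}g)^2}{\Omega_g^2}.$$
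Continuity of $\mathcal L^{\mathbf g}$ and Theorem A(ii) now give
$$\mathcal L^{\mathbf g}(\kappa,\lambda,\lambda)^2=(-1)^\ell\,\mathfrak C_{\rm exc}\,\big(1-a_p(f)p^{-r}\rho+p^{-1}\rho^2\big)^2\,\frac{\Lambda(\frac12,f\otimes\operatorname{ad}g)}{\Omega_g^2}\;\mathcal H_f .$$
Multiplying by $\mathcal L_K(\kappa)$ and applying Theorem A(i) proves (1.2).

Now let $\mathcal L_K\ne0$. If $\mathbf Y_K=0$, then (1.2) and the density of the good points show that $\mathcal L^{\mathbf g}$ vanishes on the diagonal. If $\mathbf Y_K\neq0$, put
$$\mathcal L^{\rm ad}=\frac{\mathcal L^{\mathbf g}(\kappa,\lambda,\lambda)^2\,\mathcal L_K}{4\epsilon_0\,\mathfrak C_{\rm exc}\,\mathbf Y_K^2}.$$
By (1.2) it has the required interpolation property, and by density it is the only such function. ∎
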